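\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}
\usepackage[english]{babel}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Main}{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Sm}{\mathcal{S}}

\begin{document}

\title{\LARGE{\textbf{Lipschitz Diophantine tori are KAM tori}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $n\geq 2$, $\tau\geq n-1$ and $l>2(\tau+1)$, and let $H$ be a Hamiltonian of class $C^l$ with positive definite Hessian in the momenta, not assumed to be close to an integrable one. Suppose that $H$ has an invariant Lipschitz graph on which the flow is bi-Lipschitz conjugate to a $\tau$-Diophantine linear flow. Arnaud showed that such a graph is $C^1$. We prove that it is a KAM torus. Up to an arbitrarily small loss, the graph is $C^{l-\tau-1}$ and the conjugacy is $C^{l-2\tau-1}$; the torus survives $C^l$-small perturbations; and each of its neighborhoods contains a set of positive measure of invariant tori. For any non-resonant frequency, the graph is still $C^r$ for all $r<l/2$. When the conjugacy is $C^1$, convexity can be replaced by Kolmogorov non-degeneracy. We also prove that, in every dimension, a bi-Lipschitz conjugacy between a smooth diffeomorphism of the torus and a Diophantine translation is smooth.
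\end{abstract}

\section{Introduction and main results}\label{s1}

Let $n\geq 2$, let $\T^n=\R^n/\Z^n$, let $B\subset\R^n$ be an open ball, and let $H:\T^n\times B\to\R$ be a function of class $C^l$. We denote by $\Phi^t$ the flow of the Hamiltonian system
\[ \dot q=\nabla_pH(q,p),\qquad \dot p=-\nabla_qH(q,p). \]
This paper is about the invariant tori of this flow which carry a quasi-periodic motion. Let $\omega\in\R^n$ be non-resonant, that is $k\cdot\omega\neq0$ for all $k\in\Z^n\setminus\{0\}$. By a \emph{Lipschitz quasi-periodic torus} with frequency $\omega$ we mean the graph $\mathcal T$ of a Lipschitz map $\Gamma:\T^n\to B$, for which there is a bi-Lipschitz homeomorphism $U$ of $\T^n$, homotopic to the identity, such that
\begin{equation}\label{torus}
\Phi^t(\Psi(\theta))=\Psi(\theta+t\omega),\qquad \Psi=(U,\Gamma\circ U). \tag{$*$}
\end{equation}
We say that $\mathcal T$ is \emph{non-degenerate} if at least one of the following conditions holds:
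\begin{itemize}
\item[(N1)] the matrix $\nabla_p^2H$ is positive definite on $\mathcal T$;
\item[(N2)] $U$ is a $C^1$ diffeomorphism, and $\Theta=DU^{-1}\,(\nabla^2_pH\circ\Psi)\,DU^{-\top}$ has an invertible average over $\T^n$.
\end{itemize}
Here $DU^{-1}$ and $DU^{-\top}$ are the inverse of the matrix $DU$ and of its transpose. The first condition is automatic for mechanical systems and geodesic flows, and the second is the condition of Kolmogorov. For $\gamma>0$ and $\tau\geq n-1$, we write $\omega\in D_{\gamma,\tau}$ if
\begin{equation}\label{dioph}
|k\cdot\omega|\geq\gamma|k|^{-\tau}\quad\mbox{for all } k\in\Z^n\setminus\{0\}. \tag{$D_{\gamma,\tau}$}
\end{equation}

\medskip

The theory of Kolmogorov, Arnold and Moser (\cite{Kol54}, \cite{Arn63}, \cite{Mos62}) produces such tori when $H$ is close to a non-degenerate integrable Hamiltonian. In finite differentiability, Salamon (\cite{Sal04}), building on~\cite{Mos70}, obtained a torus with any prescribed frequency in $D_{\gamma,\tau}$ as soon as $l>2(\tau+1)$. Its graph has essentially $l-\tau-1$ derivatives, and its conjugacy $l-2\tau-1$. For a prescribed frequency this threshold cannot be lowered in general (\cite{CW13}); see~\cite{Alb07} and~\cite{Pau26} for results at the borderline. A set of tori of positive measure was obtained by P\"oschel (\cite{Pos82}) with more derivatives. Bounemoura (\cite{Bou18}) reached the threshold $l>2(\tau+1)$ for the perturbation by exploiting the fact that $\Gamma$ is more regular than $U$, and Koudjinan (\cite{Kou19}) reached it for the integrable part as well.

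Far from integrable systems, invariant tori come from variational or compactness arguments, and these give at best Lipschitz estimates. One would like to know whether such a torus is a KAM torus: is it smooth, does it persist, and is it surrounded by other tori? There are regularity theorems, due to Salamon and Zehnder (\cite{SZ89}), to Salamon (\cite{Sal04}) and to Gonz\'alez-Enr\'iquez and de la Llave (\cite{GL08}). They restart the KAM iteration from the given torus, and so they require $\Psi$ to have more than $2(\tau+1)$ derivatives to begin with. When $l$ is near the threshold, they do not even apply to the tori of~\cite{Sal04} and~\cite{Bou18}. At the other end, Arnaud (\cite{Arn08}) proved that, for a Tonelli Hamiltonian, the graph of a Lipschitz quasi-periodic torus is $C^1$. To our knowledge, nothing better has been obtained from a Lipschitz or $C^1$ hypothesis, even for $n=2$ and $H$ of class $C^\infty$.

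\medskip

Our aim is to close this gap. The first result says that a Lipschitz torus has the regularity of a perturbative one, with no smallness assumption of any kind.

\begin{Main}\label{thm1}
Let $H$ be of class $C^l$ with $l>3$, and let $\mathcal T$ be a non-degenerate Lipschitz quasi-periodic torus with frequency $\omega$.

\noindent $(1)$ The map $\Gamma$ is of class $C^r$ for every $r<l/2$.

\noindent $(2)$ If $\omega\in D_{\gamma,\tau}$ and $l>2(\tau+1)$, then $\Gamma$ is of class $C^r$ for every $r<l-\tau-1$, and $U$ is a diffeomorphism of class $C^s$ for every $s<l-2\tau-1$.
\end{Main}

In particular, if $H$ is $C^\infty$ then so is $\Gamma$, even for a Liouville frequency. This is an effect of the non-degeneracy. Indeed, for a Liouville vector $\omega$, a lacunary Fourier series gives a function $u$ which is $C^2$ and not $C^3$, while $\omega\cdot\nabla u$ is $C^\infty$. The graph of $\nabla u$ then satisfies~\eqref{torus} for $H=\omega\cdot(p-\nabla u(q))$, with $U=\Id$.

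The second result says that one Lipschitz torus is enough to have a set of positive measure of them, in a robust way. We denote the $C^l$ norm by $|\,.\,|_l$.

\begin{Main}\label{thm2}
Let $H$ be of class $C^l$ with $l>2(\tau+1)$, and let $\mathcal T$ be a non-degenerate Lipschitz quasi-periodic torus with frequency $\omega\in D_{\gamma,\tau}$. Fix $\tau'>\tau$ with $l>2(\tau'+1)$, and a neighborhood $\mathcal U$ of $\mathcal T$. There exist $\epsilon>0$ and $\rho>0$ such that the following holds whenever $|H'-H|_l\leq\epsilon$.

\noindent $(1)$ For each $\omega'\in D_{\gamma/2,\tau'}$ with $|\omega'-\omega|\leq\rho$, in particular for $\omega'=\omega$, the Hamiltonian $H'$ has a quasi-periodic torus in $\mathcal U$ with frequency $\omega'$ which satisfies {\rm(N2)}.

\noindent $(2)$ These tori cover a set of positive Lebesgue measure.
\end{Main}

For an integrable $H$, one recovers the qualitative content of~\cite{Bou18} and~\cite{Kou19}, under the same condition on $l$. Another consequence is a criterion for the breakdown of a torus.

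\begin{corollary}\label{cor}
Let $\omega\in D_{\gamma,\tau}$ and $l>2(\tau+1)$, and let $(H_\sigma)_{\sigma\in\R}$ be a continuous path in $C^l$ with $\nabla^2_pH_\sigma$ positive definite. The set $\mathcal I$ of parameters for which $H_\sigma$ has a Lipschitz quasi-periodic torus with frequency $\omega$ is open. If $\sigma_k\in\mathcal I$ tends to a boundary point of $\mathcal I$ and the corresponding tori stay in a compact subset of $\T^n\times B$, then
\[ \Lip(\Psi_k)+\Lip(U_k^{-1})\longrightarrow+\infty. \]
\end{corollary}

Openness follows from Theorem~\ref{thm2}. If the Lipschitz constants were bounded along a subsequence, the Arzel\`a-Ascoli theorem would put the boundary point in $\mathcal I$, which is impossible. The criterion of Calleja and de la Llave (\cite{CL10}) gives the blow-up of Sobolev norms of high order; Corollary~\ref{cor} shows that the blow-up already occurs in the first derivatives.

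The proof of Theorem~\ref{thm1} uses a linearization theorem on the torus which is of independent interest.

\begin{Main}\label{thm3}
Let $(\varphi^t)$ be either the flow of a $C^r$ vector field on $\T^n$, $n\geq2$, or the group of iterates ($t\in\Z$) of a $C^r$ diffeomorphism of $\T^n$, $n\geq1$. Assume that
\begin{equation}\label{conj}
\varphi^t(U(\theta))=U(\theta+t\omega)
\end{equation}
for a bi-Lipschitz homeomorphism $U$ homotopic to the identity. Assume that $\omega$ satisfies~\eqref{dioph}, where for a diffeomorphism $|k\cdot\omega|$ is replaced by the distance from $k\cdot\omega$ to $\Z$. If $r>\tau+1$, then $U$ is a diffeomorphism of class $C^s$ for every $s<r-\tau$.
\end{Main}

On the circle, a Diophantine rotation number suffices, by the theorem of Herman and Yoccoz (\cite{Her79}, \cite{Yoc84}; see~\cite{KO89} for the exponents). In higher dimension, Fayad and Krikorian ask in~\cite[Question~1]{FK18} whether a topological conjugacy to a Diophantine translation has to be smooth. Theorem~\ref{thm3} gives a positive answer for bi-Lipschitz conjugacies. Together with~\cite[Proposition~2.4]{AX16}, it shows that a smooth diffeomorphism homotopic to the identity, with a Diophantine rotation vector, is smoothly linearizable if and only if the first derivatives of its iterates are uniformly bounded. We make no claim about conjugacies which are merely continuous, nor about the endpoint exponents.

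\medskip

Let us describe the main argument. Near the torus, the map $\Phi^T$ has a generating function $W_T$, and generating functions add under composition. When $\lambda$ nearly linear maps are composed, the derivatives of the highest order are therefore multiplied only by $C\lambda$, with $C$ independent of $\lambda$. The derivatives of lower order could grow much faster, but we do not estimate them from $H$. Instead, the existence of the torus forces $\Phi^T$ to stay close to a linear shear, on a suitable scale and up to a polynomial change of the momenta. As a result, the derivatives of order $l$ of $W_T$ grow almost linearly in $T$. Since the twist of $\Phi^T$ is of order $T$, the function $W_T$ determines $\Gamma$ on a ball of radius $\delta$ up to an error $\delta/T$. We can take $T$ almost as large as $\delta^{1-l/2}$, which gives the exponent $l/2$ without any small divisor.

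The rescaling of long orbit segments towards a shear comes from renormalization theory (\cite{Mac83}). The use of a weak conjugacy to drive a renormalization into a perturbative regime appears, for one-frequency cocycles, in the work of Avila and Krikorian (\cite{AK06}). Other borrowed ideas are credited where they are used.

\section{Linearization theorem on the torus}\label{s2}

In this section we prove Theorem~\ref{thm3}. Throughout the paper, maps on $\T^n$ are identified with their lifts to $\R^n$, we write $V=U^{-1}$ for the inverse map, and $B_\delta(x)$ is the open Euclidean ball. For a non-integer $r>0$, we denote by $[f]_r$ the H\"older seminorm of exponent $r-\lfloor r\rfloor$ of the derivatives of order $\lfloor r\rfloor$. It vanishes on polynomials of degree at most $\lfloor r\rfloor$. On a fixed ball, or on a product of two balls, we have the interpolation inequality
\begin{equation}\label{interp}
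|f|_r\leq C(|f|_0+[f]_r).
\end{equation}
For $r>1$ we also have $|f\circ g|_r\leq C|f|_r$, where $C$ depends on a bound for $|g|_r$. Regularity will always be obtained from the following classical criterion (\cite{Cam64}).

\begin{proposition}\label{camp}
Let $f$ be continuous on $\R^n$, let $m$ be an integer and let $0<\sigma<m+1$. Let $\delta_j$ be a geometric sequence tending to zero. If on every ball of radius $\delta_j$ the function $f$ is within $C\delta_j^\sigma$ of a polynomial of degree at most $m$, then $f$ is of class $C^{\sigma'}$ for all $\sigma'<\sigma$.
\end{proposition}

\subsection{Affine approximation}

We first show that the maps $\varphi^t$ look affine on small scales, uniformly in $t$. The first part of the statement is a known property of bounded cocycles over minimal systems (see~\cite{CNP13}); we include the short proof.

\begin{proposition}\label{affine}
Let $(\varphi^t)$, $t\in\R$ or $t\in\Z$, be a group of $C^1$ diffeomorphisms satisfying~\eqref{conj}, where $U$ is bi-Lipschitz and the translations by $t\omega$ act minimally.

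\noindent $(1)$ There is a continuous field $P$ of positive definite symmetric matrices on $\T^n$ such that $P(\varphi^tx)=D\varphi^t(x)P(x)D\varphi^t(x)^\top$.

\noindent $(2)$ There is a non-decreasing function $\kappa$, tending to zero at zero, such that on every ball of radius $\delta$ each $\varphi^t$ is within $\kappa(\delta)\delta$ of an affine map.
\end{proposition}

\begin{proof}
The matrices $D\varphi^t$ and their inverses are uniformly bounded. Hence the action
\[ (x,A)\longmapsto(\varphi^tx,D\varphi^t(x)A) \]
on $\T^n\times GL_n(\R)$ has a compact minimal set $\mathcal M$, and $\mathcal M$ projects onto $\T^n$. The action commutes with right multiplication, and $\mathcal G=\{g\;|\;\mathcal Mg=\mathcal M\}$ is a compact group. If $(x,A)$ and $(x,A')$ belong to $\mathcal M$, the minimal sets $\mathcal MA^{-1}A'$ and $\mathcal M$ intersect, so $A^{-1}A'\in\mathcal G$. Choose a positive definite $Q$ with $gQg^\top=Q$ for all $g\in\mathcal G$, and set $P(x)=AQA^\top$ for $(x,A)\in\mathcal M$. This is a well-defined equivariant map. Its graph is compact, so it is continuous, and $(1)$ follows.

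The measurable function $DU^{-1}(P\circ U)DU^{-\top}$ is invariant under the translations by $t\omega$, so it is almost everywhere equal to a constant $Q_0$. This means that $DU(\theta)$ is an isometry from the norm $|Q_0^{-1/2}v|$ to the norm $|P(U(\theta))^{-1/2}v|$. Let $\theta_i\to\theta$ and $\delta_i\to0$. The maps
\[ v\longmapsto\delta_i^{-1}\big(U(\theta_i+\delta_iv)-U(\theta_i)\big) \]
are uniformly bi-Lipschitz, so a subsequence converges locally uniformly, together with the inverses. Since $P$ is continuous, the limit and its inverse are $1$-Lipschitz for the two Euclidean norms above. The limit is thus an isometry fixing the origin, hence linear. Arguing by contradiction, we conclude that $U$ and $V$ are within $o(\delta)$ of an affine map on every ball of radius $\delta$, uniformly in the ball. As $\varphi^t=U(V+t\omega)$, this gives $(2)$.
\end{proof}

\subsection{Growth of derivatives}

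From now on we assume the hypotheses of Theorem~\ref{thm3}. Necessarily $\tau\geq1$, so $r>2$, and we may assume that $r$ is not an integer.

\begin{proposition}\label{growth}
For every $\varepsilon>0$ there is $C_\varepsilon$ such that $[\varphi^t]_r\leq C_\varepsilon T^{1+\varepsilon}$ for all $T\geq1$ and $0\leq t\leq T$.
\end{proposition}

\begin{proof}
Let $L=\sup_t\Lip(\varphi^t)$. The constants $C$ and $c$ below depend only on $n$, $r$ and $L$. Fix an integer $\lambda\geq2$ and put $\eta=c/\lambda$, with $c$ small. Choose $M_0$ so large that $M_0\delta^{r-1}\leq\eta$ implies $\kappa(2L\delta)\leq\eta$. For an integer $T\geq1$, let
\[ M(T)=\max\Big\{M_0,\ \sup_{0\leq t\leq T}[\varphi^t]_r\Big\}. \]
It is enough to prove that $M(\lambda T)\leq C\lambda M(T)$, since we can then choose $\lambda$ with $C\leq\lambda^\varepsilon$.

Define $\delta$ by $M(T)\delta^{r-1}=\eta$. Write $t\in[0,\lambda T]$ as $t_0+\dots+t_{\lambda-1}$ with $0\leq t_i\leq T$. Given $x$, let $x_i$ and $A_i$ be the value and the derivative of $\varphi^{t_0+\dots+t_{i-1}}$ at $x$, and set
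\[ \varphi_i(\xi)=\delta^{-1}A_{i+1}^{-1}\big(\varphi^{t_i}(x_i+\delta A_i\xi)-x_{i+1}\big),\qquad|\xi|\leq2. \]
Then $[\varphi_i]_r\leq C\eta$, and by Proposition~\ref{affine} the map $\varphi_i$ is within $C\eta$ of an affine map. By~\eqref{interp}, this closeness holds in the $C^r$ norm. Since $\varphi_i(0)=0$ and $D\varphi_i(0)=\Id$, we get $|\varphi_i-\Id|_r\leq C\eta$.

On the unit ball, let $\psi_i=\varphi_{i-1}\circ\dots\circ\varphi_0$. As long as $|\psi_i-\Id|_r\leq1$, we have
\[ |\psi_{i+1}-\psi_i|_r=|(\varphi_i-\Id)\circ\psi_i|_r\leq C\eta. \]
For $c$ small this gives $|\psi_\lambda-\Id|_r\leq C\lambda\eta$. Now $\psi_\lambda(\xi)=\delta^{-1}A_\lambda^{-1}(\varphi^t(x+\delta\xi)-\varphi^t(x))$. So the seminorm $[\varphi^t]_r$ on $B_\delta(x)$ is at most $C\lambda M(T)$. Moreover $|D^k\varphi^t(x)|\leq C\lambda M(T)\delta^{r-k}$ for $k=\lfloor r\rfloor\geq2$, and this takes care of pairs of points at distance at least $\delta$.
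\end{proof}

\subsection{Averaging along orbits}

Fix a smooth non-zero function $\chi\geq0$ supported in $(0,1)$. For $T$ large, let $\langle\,.\,\rangle_T$ be the average in $t$ for the probability measure on $\R$, or on $\Z$, with density proportional to $\chi(t/T)$. Such weighted averages are known to converge quickly (see~\cite{DY18}). We need the following estimate. Here and below, $C^s$ for $s=1$ may be read as Lipschitz.

\begin{proposition}\label{birk}
For $s\geq1$, $\varepsilon>0$ and $g\in C^s(\T^n)$, we have
\[ \Big|\langle g(\theta+t\omega)\rangle_T-\int_{\T^n}g\Big|\leq C|g|_s\,T^{-s/\tau+\varepsilon}, \]
where $C$ depends on $\omega$ only through $\gamma$ and $\tau$.
\end{proposition}

\begin{proof}
Let $N=T^{1/\tilde\tau}$ with $\tilde\tau>\tau$. By Jackson's theorem, $g$ is within $C|g|_sN^{-s}$ of a trigonometric polynomial of degree $N$. For $0<|k|\leq N$ and any $A>0$, integration by parts, preceded by Poisson summation in the discrete case, gives
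\[ |\langle e^{2\pi i t k\cdot\omega}\rangle_T|\leq C_A(\gamma TN^{-\tau})^{-A}. \]
As $TN^{-\tau}$ is a positive power of $N$, the non-constant harmonics contribute $O(|g|_sN^{-s})$ if $A$ is large. It remains to take $\tilde\tau$ close to $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Suppose that $U$ is $C^s$ with $1\leq s<r-\tau$; this is true for $s=1$. The function $g=\Id-U$ is periodic, and~\eqref{conj} gives
\[ V(x)=\varphi^t(x)-t\omega+g(V(x)+t\omega). \]
Apply $\langle\,.\,\rangle_T$ to this identity. By Taylor's formula and Propositions~\ref{growth} and~\ref{birk}, on every ball of radius $\delta$ the map $V$ is within
\[ CT^{\varepsilon}(T\delta^r+T^{-s/\tau}) \]
of a polynomial of degree $\lfloor r\rfloor$. Take $T=\delta^{-r\tau/(s+\tau)}$. Proposition~\ref{camp} shows that $V$ is $C^{s'}$ for every $s'<rs/(s+\tau)$, and this bound is larger than $s$. Since $V$ is bi-Lipschitz, $DV$ is invertible, so $U$ is $C^{s'}$ as well. The iterates of $s\mapsto rs/(s+\tau)$ starting from $1$ increase to $r-\tau$, which proves the theorem.
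\end{proof}

\section{Proof of Theorem~\ref{thm1}}\label{s3}

We may assume that $l$ is not an integer. Multiplying $H$ by a bump function equal to one near $\mathcal T$, we may also assume that $H$ is defined and compactly supported in $\T^n\times\R^n$. We denote by $\varphi^t=U(V+t\omega)$ the projection to $\T^n$ of the flow on $\mathcal T$. It is generated by
\[ Y(x)=\nabla_pH(x,\Gamma(x)). \]

\subsection{Twist along the torus}

Let $a_T(x)$ and $b_T(x)$ be the derivatives of the $q$-component of $\Phi^T$ with respect to $q$ and to $p$, at the point $(x,\Gamma(x))$. They are continuous in $x$. We also set
\[ N_T(x)=\int_0^TD\varphi^t(x)^{-1}\,\nabla_p^2H\big(\Phi^t(x,\Gamma(x))\big)\,D\varphi^t(x)^{-\top}\,dt. \]
In the next statement, the $C^1$ regularity in the convex case is the theorem of Arnaud, and our proof of it is a form of her argument with Green bundles.

\begin{proposition}\label{twist}
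We have $\Gamma=\nabla u$ for a function $u\in C^2(\R^n)$, and $b_T=D\varphi^T\,N_T$. There exist $L\geq1$, $T_0\geq1$ and a non-decreasing function $\kappa$, tending to zero at zero, such that for all $t\in\R$ and $T\geq T_0$:
\begin{itemize}
\item[{\rm(T1)}] $|D\varphi^t|\leq L$, $\quad|b_T|,|N_T|\leq LT$, $\quad|b_T^{-1}|,|N_T^{-1}|\leq L/T$;
\item[{\rm(T2)}] on every ball of radius $\delta$, $\varphi^t$ is within $\kappa(\delta)\delta$ of an affine map;
\item[{\rm(T3)}] $|D\varphi^T(x)-D\varphi^T(y)|\leq LT^{-1}|b_T(x)-b_T(y)|+\kappa(|x-y|)$.
\end{itemize}
\end{proposition}

\begin{proof}
The pull-back of the symplectic form by $\Psi$ is a bounded measurable form which is invariant under the linear flow. It is therefore constant, and it vanishes because it is exact. So $D\Gamma$ is symmetric almost everywhere, and $\Gamma=\nabla u$.

Let $x$ be a point where $D\Gamma$ exists and is symmetric. Then $X=D\varphi^t(x)$ and $Z=D(\Gamma\circ\varphi^t)(x)$ exist for all $t$, and $X$ and $X^{-1}$ are uniformly bounded. The pair $(X,Z)$ solves the variational equation, and so does the derivative $(b_t,d_t)$ of $\Phi^t$ with respect to $p$. As the flow is symplectic, $X^\top Z$ is symmetric and $X^\top d_t-Z^\top b_t=\Id$. Hence $d_t=ZX^{-1}b_t+X^{-\top}$, and the variational equation becomes
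\[ \dot b_t=\dot XX^{-1}b_t+\nabla_p^2H\,X^{-\top}. \]
This integrates to $b_T=D\varphi^T N_T$. Under (N1), the bounds (T1) follow at once. Under (N2), they follow for large $T$ from unique ergodicity, because
\begin{equation}\label{NT}
N_T(U(\theta))=DU(\theta)\Big(\int_0^T\Theta(\theta+t\omega)\,dt\Big)DU(\theta)^\top.
\end{equation}
So far (T1) holds almost everywhere, but the bound on $b_T^{-1}$ extends to every point by continuity. From $D\varphi^T=a_T+b_TD\Gamma$ we see that $D\Gamma$ agrees almost everywhere with the uniform limit of the continuous functions $-b_T^{-1}a_T$. Thus $\Gamma$ is $C^1$, and all of the above holds everywhere.

Proposition~\ref{affine} now applies and gives (T2). Under (N2), the maps $D\varphi^t$ are equicontinuous, which gives (T3). Under (N1), write $P=P(x)$ and $P'=P(\varphi^Tx)$. Then
\[ P'^{-1/2}\,\frac{b_T}{T}\,P^{-1/2}=\big(P'^{-1/2}D\varphi^TP^{1/2}\big)\Big(P^{-1/2}\,\frac{N_T}{T}\,P^{-1/2}\Big) \]
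is the product of an orthogonal matrix and a positive definite one. The orthogonal factor in the polar decomposition is a Lipschitz function on compact subsets of $GL_n(\R)$. Since the field $P$ is uniformly continuous, (T3) follows after increasing $L$ and $\kappa$.
\end{proof}

\subsection{Renormalization step}

For a function $W(y,y')$, we denote by $\partial_1W$ and $\partial_2W$ its two partial gradients, and by $\partial_{12}W$ the derivative of $\partial_1W$ with respect to $y'$. Let $\eta>0$, $\delta>0$ and $T\geq T_0$. We say that $(T,\delta)$ is \emph{$\eta$-good} if for every $x\in\R^n$, with $x'=\varphi^T(x)$, there is a function $W$ of class $C^l$ on $B_\delta(x)\times B_\delta(x')$ such that
\begin{equation}\label{G1}
\Phi^T\big(y,-\partial_1W(y,y')\big)=\big(y',\partial_2W(y,y')\big),\qquad\partial_1W(x,x')=-\Gamma(x),
\end{equation}
and
\begin{equation}\label{G2}
|\partial_{12}W-\partial_{12}W(x,x')|_0\leq\eta T^{-1},\qquad[W]_l\leq\eta T^{-1}\delta^{2-l}.
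\end{equation}
For such a function and for $|y-x|<\delta/L$, we have at the point $(y,\varphi^Ty)$
\begin{equation}\label{ontorus}
\partial_1W=-\Gamma(y),\qquad\partial_2W=\Gamma(\varphi^Ty),\qquad\partial_{12}W=-b_T(y)^{-1}.
\end{equation}
Indeed, $p=-\partial_1W(y,\varphi^Ty)$ and $p=\Gamma(y)$ are two continuous solutions of the equation which says that $\Phi^T(y,p)$ lies above $\varphi^Ty$. They agree at $y=x$. The set where they agree is closed, and it is open because $b_T$ is invertible. This gives the first identity, and the other two follow from~\eqref{G1}.

\begin{proposition}\label{step}
Let $0<\alpha<l/2-1$. There exist an integer $\lambda\geq2$ and $0<\eta\leq(2L)^{-1}$, which depend only on $n$, $l$, $\alpha$ and $L$, with the following property. If $(T,\delta)$ is $\eta$-good and $\kappa(\delta)\leq\eta^2$, then $(\lambda T,\lambda^{-1/\alpha}\delta)$ is $\eta$-good.
\end{proposition}

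\begin{proof}
The constants $C$, $c$ and those implicit in $O(\,.\,)$ depend only on $n$, $l$ and $L$. We write $C_\lambda$ and $O_\lambda$ when they may also depend on $\lambda$ and $\alpha$. We will choose $\lambda$ large, and then $\eta$ small.

\medskip

\noindent\textit{Rescaling.} Fix $x$. For $0\leq i\leq\lambda$, let $x_i=\varphi^{iT}(x)$ and $A_i=D\varphi^{iT}(x)$. For $i<\lambda$, let $W_i$ be a function satisfying~\eqref{G1} and~\eqref{G2} at $x_i$. Put $\varrho=\delta/(5L^2)$, and for $|\xi|,|\xi'|\leq4$ define
\begin{align*}
w_i(\xi,\xi')&=T\varrho^{-2}\,W_i(x_i+\varrho A_i\xi,\ x_{i+1}+\varrho A_{i+1}\xi'),\\
u_i(\xi)&=T\varrho^{-2}\,u(x_i+\varrho A_i\xi),\\
\varphi_i(\xi)&=\varrho^{-1}A_{i+1}^{-1}\big(\varphi^T(x_i+\varrho A_i\xi)-x_{i+1}\big).
\end{align*}
By~\eqref{ontorus} we have $\partial_{12}w_i(0,0)=-S_i^{-1}$, where $S_i=T^{-1}A_i^{-1}N_T(x_i)A_i^{-\top}$ is symmetric. The sum $S=S_0+\dots+S_{\lambda-1}$ is equal to $T^{-1}N_{\lambda T}(x)$. So (T1) gives
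\begin{equation}\label{S}
|S_i|\leq C,\qquad|S_i^{-1}|\leq C,\qquad|S^{-1}|\leq C/\lambda.
\end{equation}
By~\eqref{G2}, we have $[w_i]_l\leq C\eta$ and $|\partial_{12}w_i+S_i^{-1}|_0\leq C\eta$. Since $l-2>1$, the inequality~\eqref{interp} bounds the first derivatives of $\partial_{12}w_i$ by $C\eta$, and hence
\begin{equation}\label{mixed}
\partial_{12}w_i(\xi,\xi')=-S_i^{-1}+O\big(\eta(|\xi|+|\xi'|)\big).
\end{equation}

By~\eqref{G2}, \eqref{ontorus} and (T1), the oscillation of $b_T$ on $B_{\delta/L}(x_i)$ is at most $C\eta T$. Then (T3) gives $D\varphi_i=\Id+O(\eta)$. Using (T2) and $\varphi_i(0)=0$, we find matrices $G_i$ such that
\begin{equation}\label{lin}
\varphi_i(\xi)=G_i\xi+O(\eta^2),\qquad G_i=\Id+O(\eta).
\end{equation}
In particular, each $\xi'$ with $|\xi'|\leq2$ has a preimage $\varphi_i^{-1}(\xi')=G_i^{-1}\xi'+O(\eta^2)$, of norm at most $3|\xi'|/2$.

\medskip

\noindent\textit{Use of the invariant torus.} Let
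\[ E_i(\xi,\xi')=w_i(\xi,\xi')+u_i(\xi)-u_{i+1}(\xi'). \]
By~\eqref{ontorus}, the gradient of $E_i$ vanishes on the graph of $\varphi_i$. Adding a constant to $W_i$, we may assume that $E_i$ vanishes there too. For $|\xi|\leq3$ and $|\xi'|\leq2$, the estimates~\eqref{mixed} and~\eqref{lin} give
\begin{align*}
\partial_1E_i(\xi,\xi')&=\partial_1w_i(\xi,\xi')-\partial_1w_i(\xi,\varphi_i(\xi))\\
&=S_i^{-1}(G_i\xi-\xi')+O\big(\eta(|\xi|+|\xi'|)|\xi'-\xi|+\eta^2\big).
\end{align*}
We integrate this along the segment from $\varphi_i^{-1}(\xi')$ to $\xi$. For $|\xi|,|\xi'|\leq2$ we obtain
\begin{equation}\label{E}
E_i(\xi,\xi')=Q_i(\xi,\xi')+O\big(\eta(|\xi|+|\xi'|)|\xi'-\xi|^2+\eta^2\big),
\end{equation}
where $Q_i(\xi,\xi')=\frac12S_i^{-1}(G_i\xi-\xi')\cdot(\xi-G_i^{-1}\xi')$ is a quadratic form. In particular
\[ E_i=K_i+O(\eta),\qquad K_i(\xi,\xi')=\tfrac12S_i^{-1}(\xi'-\xi)\cdot(\xi'-\xi). \]
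By Taylor's formula, $w_i$ is within $C\eta$ of a polynomial of degree at most $\lfloor l\rfloor$. Setting $\xi'=0$ or $\xi=0$ in the definition of $E_i$, we deduce that on the ball of radius $2$ each of $u_0,\dots,u_\lambda$ is within $C\eta$ of a polynomial $\pi_i$ of degree at most $\lfloor l\rfloor$. No bound on these polynomials will be needed. Define $R_i$ by
\[ w_i(\xi,\xi')=\pi_{i+1}(\xi')-\pi_i(\xi)+K_i(\xi,\xi')+R_i(\xi,\xi'). \]
Then $|R_i|_0\leq C\eta$ and $[R_i]_l=[w_i]_l\leq C\eta$. By~\eqref{interp},
\begin{equation}\label{R}
|R_i|_l\leq C\eta\quad\mbox{on }\{|\xi|,|\xi'|\leq2\}.
\end{equation}

\medskip

\noindent\textit{Composition.} Consider the total action
\[ \mathcal A=\sum_{i=0}^{\lambda-1}w_i(\xi_i,\xi_{i+1})=\pi_\lambda(\xi_\lambda)-\pi_0(\xi_0)+\sum_{i=0}^{\lambda-1}(K_i+R_i)(\xi_i,\xi_{i+1}), \]
with fixed endpoints $\zeta=(\xi_0,\xi_\lambda)$. The quadratic part $\sum K_i$ has a unique critical point $\bar\xi(\zeta)$. It is linear in $\zeta$, and it is given by $\bar\xi_{i+1}-\bar\xi_i=S_iS^{-1}(\xi_\lambda-\xi_0)$. By~\eqref{S},
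\begin{equation}\label{bar}
|\bar\xi_i|\leq C|\zeta|,\qquad|\bar\xi_{i+1}-\bar\xi_i|\leq C|\zeta|/\lambda.
\end{equation}
We restrict to $|\zeta|\leq c$, so that $|\bar\xi_i|\leq1$. Write $\xi_i=\bar\xi_i+v_i$, with $v_0=v_\lambda=0$ and $|v_i|\leq1$. Then
\[ \sum_i K_i(\xi_i,\xi_{i+1})=K(\zeta)+\hat K(v) \]
for two quadratic forms $K$ and $\hat K$. The Hessian of $\hat K$ has an inverse bounded by $C_\lambda$. Indeed, $\nabla\hat K(v)$ determines the successive differences of the vectors $p_i=S_i^{-1}(v_{i+1}-v_i)$, and the relation $\sum S_ip_i=0$ then determines $p_0$, since $S$ is invertible.

By~\eqref{R} and the contraction principle, for $\eta$ small $\mathcal A$ has a unique critical point $v(\zeta)$, and $|v|_{l-1}\leq C_\lambda\eta$. By~\eqref{ontorus} and uniqueness, $v(0)=0$. Let $w(\zeta)$ be the critical value, and set
\begin{equation}\label{Wplus}
W^+(x+\varrho\xi_0,\ x_\lambda+\varrho A_\lambda\xi_\lambda)=T^{-1}\varrho^2\,w(\xi_0,\xi_\lambda).
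\end{equation}
At a critical point the momenta of consecutive orbit segments agree. Therefore $W^+$ satisfies~\eqref{G1} for the time $\lambda T$.

We need two estimates on $w$. Since $v(\zeta)$ is critical, its variation does not contribute to the derivative of $w$, so
\[ D\big(w-\pi_\lambda+\pi_0-K\big)(\zeta)=\sum_{i=0}^{\lambda-1}DR_i\big(\xi_i(\zeta),\xi_{i+1}(\zeta)\big)\,D(\bar\xi_i,\bar\xi_{i+1}). \]
The last factor is a constant matrix of norm at most $C$. The maps $\zeta\mapsto\xi_i(\zeta)$ have $C^{l-1}$ norm at most $C+C_\lambda\eta\leq2C$. By~\eqref{R}, each summand has $C^{l-1}$ norm $O(\eta)$. Thus $w$ is $C^l$ and
\begin{equation}\label{top}
[w]_l\leq C\lambda\eta.
\end{equation}
Next, $v$ and $DR_i$ are $O_\lambda(\eta)$, so $w(\zeta)$ differs from $\mathcal A(\bar\xi(\zeta))$ by $O_\lambda(\eta^2)$. Summing~\eqref{E} over $i$ and using~\eqref{bar}, we get
\begin{equation}\label{low}
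w(\zeta)=u_\lambda(\xi_\lambda)-u_0(\xi_0)+Q(\zeta)+O(\lambda^{-1}\eta|\zeta|^3)+O_\lambda(\eta^2)
\end{equation}
for some quadratic form $Q$.

\medskip

\noindent\textit{Conclusion.} Let $\delta^+=\lambda^{-1/\alpha}\delta$ and $h=5L^3\lambda^{-1/\alpha}$. In the variables of~\eqref{Wplus}, the set $B_{\delta^+}(x)\times B_{\delta^+}(x_\lambda)$ is contained in $\{|\xi_0|,|\xi_\lambda|\leq h\}$. For $\lambda$ large, this set lies in $\{|\zeta|\leq c\}$. For $|\xi|,|\xi'|\leq1$, let
\[ F(\xi,\xi')=\lambda h^{-2}\big(w(h\xi,h\xi')-w(h\xi,0)-w(0,h\xi')+w(0,0)\big). \]
By~\eqref{top}, $[F]_l\leq C\lambda^2h^{l-2}\eta$. The functions $u_0$ and $u_\lambda$ cancel in $F$, so by~\eqref{low} the function $F$ is within $Ch\eta+C_\lambda\eta^2$ of a bilinear form. We apply~\eqref{interp} to the difference, which bounds the oscillation of $\partial_{12}F$. Going back to $W^+$, we find on $B_{\delta^+}(x)\times B_{\delta^+}(x_\lambda)$
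\begin{align*}
|\partial_{12}W^+-\partial_{12}W^+(x,x_\lambda)|_0&\leq\big(Ch+C\lambda^2h^{l-2}+C_\lambda\eta\big)\,\eta(\lambda T)^{-1},\\
[W^+]_l&\leq C\lambda^2h^{l-2}\,\eta(\lambda T)^{-1}(\delta^+)^{2-l}.
\end{align*}
Since $(l-2)/\alpha>2$, both $h$ and $\lambda^2h^{l-2}$ tend to zero as $\lambda$ tends to infinity. We fix $\lambda$ such that $Ch+C\lambda^2h^{l-2}\leq1/2$, and then $\eta$ so small that the previous requirements hold and $C_\lambda\eta\leq1/2$. This gives~\eqref{G2}.
\end{proof}

\subsection{Iteration and regularity}

\begin{proposition}\label{iterative}
Let $0<\alpha<l/2-1$, and let $\lambda$ and $\eta$ be given by Proposition~\ref{step}. There exists $0<\delta_0\leq1$, which depends only on $n$, $l$, $\alpha$, $L$, $T_0$, $\kappa$ and a bound for $|H|_l$, such that with
\[ T_j=\lambda^jT_0,\qquad\delta_j=\lambda^{-j/\alpha}\delta_0, \]
the pair $(T,\delta_j)$ is $\eta$-good for all $j\geq0$ and all $T\in[T_j,2T_j]$.
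\end{proposition}

\begin{proof}
For $T\in[T_0,2T_0]$, the derivatives of $\Phi^T$ are uniformly bounded in $C^{l-2}$, and $b_T^{-1}$ is bounded. By the implicit function theorem, near the orbit of $(x,\Gamma(x))$ the graph of $\Phi^T$ is parametrized by the initial and final positions $(y,y')$, on balls of a uniform radius. The form $p'\cdot dy'-p\cdot dy$ is closed on this graph. A primitive $W$ satisfies~\eqref{G1}, and its gradient is uniformly bounded in $C^{l-1}$. As $l>3$, the inequalities~\eqref{G2} hold if $\delta_0$ is small. We also require $\kappa(\delta_0)\leq\eta^2$, and we conclude by induction with Proposition~\ref{step}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $s=1$, or let $s\in(1,l-1)$ be a non-integer such that $U$ and $V$ are $C^s$. We claim that
\begin{equation}\label{claim}
\Gamma\in C^r\quad\mbox{for every } r<\frac{l-1+s}{2}.
\end{equation}
Apply Proposition~\ref{iterative} with $T=T_j$. Let $\delta=c\,\delta_j^{(l-2)/(l-1-s)}$, where $c$ is a small constant. Since $s\geq1$, we have $\delta\leq c\delta_j$.

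Fix $x$, and let $\Pi$ be the Taylor polynomial of $\varphi^T$ at $x$ made of the terms of degree less than $s$. It is the constant $\varphi^T(x)$ if $s=1$. The maps $\varphi^t=U(V+t\omega)$ are $C^s$ uniformly in $t$. So on $B_\delta(x)$ we have $\varphi^T=\Pi+O(\delta^s)$, and both maps take values within $C\delta$ of $\varphi^T(x)$. By~\eqref{ontorus}, and since $\partial_{12}W=O(T^{-1})$,
\[ \Gamma(y)=-\partial_1W(y,\Pi(y))+O(T^{-1}\delta^s),\qquad y\in B_\delta(x). \]
We now replace $\partial_1W$ by its Taylor polynomial of degree $\lfloor l\rfloor-1$ at $(x,\varphi^Tx)$. By~\eqref{G2}, the error is $O(T^{-1}\delta_j^{2-l}\delta^{l-1})$, which is again $O(T^{-1}\delta^s)$. Hence on $B_\delta(x)$ the map $\Gamma$ is within
\[ O(T^{-1}\delta^s)=O(\delta^\sigma),\qquad\sigma=s+\alpha\,\frac{l-1-s}{l-2}, \]
of a polynomial of degree at most $l^2$. The radii $\delta$ form a geometric sequence, and $\sigma$ tends to $(l-1+s)/2$ as $\alpha$ tends to $l/2-1$. So~\eqref{claim} follows from Proposition~\ref{camp}. The case $s=1$ is part $(1)$ of the theorem.

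For part $(2)$, let $s_*$ be the supremum of those $s\in[1,l-2\tau-1)$ for which $U$ and $V$ are $C^s$. By~\eqref{claim}, the vector field $Y$ is $C^r$ for every $r<(l-1+s_*)/2$, and this bound is at least $l/2>\tau+1$. Theorem~\ref{thm3} then gives
\[ s_*\geq\frac{l-1+s_*}{2}-\tau, \]
that is $s_*=l-2\tau-1$. With this value, \eqref{claim} shows that $\Gamma$ is $C^r$ for every $r<l-\tau-1$.
\end{proof}

\section{Proof of Theorem~\ref{thm2}}\label{s4}

We keep the reductions of Section~\ref{s3}, and we multiply $H'$ by the same bump function. Put $\nu=\tau'+1$, and fix $0<\beta<1$ with $l\geq2\nu+2\beta$. By Theorem~\ref{thm1},
\begin{equation}\label{known}
U,V\in C^{1+\beta},\qquad\Gamma\in C^{\nu+\beta}.
\end{equation}
In particular (N2) holds in all cases. The torus is still too rough to serve as a change of coordinates. We will use it to construct a very accurate analytic approximate torus, from which the usual iteration can start.

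\subsection{Analytic smoothing}

Let $\Sm_\delta$ be the convolution on $\R^d$ at scale $\delta$ with a kernel whose Fourier transform is smooth, real, even, compactly supported and equal to one near the origin. The function $\Sm_\delta f$ is entire. The operator $\Sm_\delta$ commutes with derivatives, fixes affine functions and preserves periodicity. We call $\{|\mathrm{Im}\,z|\leq\sigma\}$ the strip $\sigma$. For any fixed $A\geq1$, we have the following standard estimates (see~\cite{Sal04} for the first two; the third follows from the decay of Fourier coefficients).
\begin{itemize}
\item[(S1)] $|\Sm_\delta f|\leq C|f|_0$ on the strip $A\delta$.
\item[(S2)] $|\Sm_\delta f-f|\leq C\delta^m|f|_m$ on $\R^d$. For $\delta'\leq\delta$, $|\Sm_\delta f-\Sm_{\delta'}f|\leq C\delta^m|f|_m$ on the strip $A\delta'$.
\item[(S3)] If $f$ is periodic, analytic and bounded by one on a strip $\sigma$ with $2A\delta\leq\sigma\leq1$, then $|\Sm_\delta f-f|\leq C\sigma^{-d}e^{-c\sigma/\delta}$ on the strip $A\delta$.
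\end{itemize}
Let $\mathcal V_r=\{(\theta,I)\in\C^n/\Z^n\times\C^n\;|\;|\mathrm{Im}\,\theta|\leq r,\ |I|\leq r\}$.

\begin{proposition}\label{approx}
There is a constant $C_0$ such that the following holds for all sufficiently small $r>0$. There exist $\delta\geq r$ with $\delta^{\nu+\beta}\leq r^{\nu+\beta/2}$, and a real-analytic symplectic map $F_0$ on $\mathcal V_r$, affine in $I$ and with $|DF_0|\leq C_0$, such that $G=(\Sm_\delta H)\circ F_0$ satisfies on $\mathcal V_r$
\[ |G(\theta,0)-e|\leq C_0r^{2\nu+\beta},\qquad|\nabla_IG(\theta,0)-\omega|\leq C_0r^{\nu+\beta/2},\qquad|\nabla_I^2G|\leq C_0, \]
where $e$ is the value of $H$ on $\mathcal T$. As $r\to0$, $F_0(\,.\,,0)$ converges to $\Psi$ in $C^1(\T^n)$ and $\nabla_I^2G(\,.\,,0)$ converges uniformly to $\Theta$ on $\T^n$.
\end{proposition}

\begin{proof}
Fix an integer $J$ with $(J-1)\beta\geq\nu+\beta$, and then $\varepsilon>0$ with
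\[ (1+(J+1)\varepsilon)(\nu+\beta/2)<\nu+\beta. \]
Let $\sigma_k=\delta^{1+k\varepsilon}$, and define $\delta$ by $r=\sigma_{J+1}/2$. The constants below do not depend on $\delta$. Set
\[ H_0=\Sm_\delta H,\qquad\tilde u=\Sm_\delta u,\qquad\tilde Y(x)=\nabla_pH_0(x,\nabla\tilde u(x)). \]
By (S1), $\nabla^2\tilde u$ and $\tilde Y$ are bounded on the strip $\delta$. By~\eqref{known} and (S2), both $\nabla\tilde u-\Gamma$ and $\tilde Y-Y$ are $O(\delta^{\nu+\beta})$ on $\T^n$.

\medskip

\noindent\textit{The angles.} For $1\leq k\leq J$, we construct real-analytic diffeomorphisms $U_k$ such that $|V\circ U_k-\Id|_1=O(\delta^\beta)$ on $\T^n$, and such that on the strip $\sigma_k$ the matrices $DU_k$ and $DU_k^{-1}$ are bounded and
\[ DU_k^{-1}\,(\tilde Y\circ U_k)=\omega+g_k,\qquad g_k=O(\delta^{(k-1)\beta}+\delta^{\nu+\beta}). \]
The map $U_1=\Sm_\delta U$ has these properties. Given $U_k$, let $w=V\circ U_k-\Id$. Since $DV\,Y=\omega$, we have $(\Id+Dw)(\omega+g_k)=\omega+O(\delta^{\nu+\beta})$ on $\T^n$. Therefore
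\[ Dw\,\omega+g_k=O(\delta^{k\beta}+\delta^{\nu+\beta})\quad\mbox{on }\T^n. \]
Apply $\Sm_{\sigma_{k+1}}$ to this relation, and let $\tilde w=\Sm_{\sigma_{k+1}}w$. By (S3), the smoothing changes $g_k$ by less than any power of $\delta$. By (S1), on the strip $2\sigma_{k+1}$ we get
\[ D\tilde w\,\omega+g_k=O(\delta^{k\beta}+\delta^{\nu+\beta}),\qquad D\tilde w=O(\delta^\beta). \]
As $\tilde w$ is real on $\T^n$ and has a small derivative, $\Id+\tilde w$ has an inverse which maps the strip $\sigma_{k+1}$ into the strip $2\sigma_{k+1}$. Put $U_{k+1}=U_k\circ(\Id+\tilde w)^{-1}$. Then
\[ g_{k+1}\circ(\Id+\tilde w)=D\tilde w\,\omega+g_k+D\tilde w\,g_k,\qquad V\circ U_{k+1}=(\Id+w)\circ(\Id+\tilde w)^{-1}, \]
which completes the induction. At the last step, $g_J=O(\delta^{\nu+\beta})$.

\medskip

\noindent\textit{The actions.} Consider the symplectic map
\[ \tilde F(\theta,I)=\big(U_J(\theta),\ \nabla\tilde u(U_J(\theta))+DU_J(\theta)^{-\top}I\big). \]
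On $\mathcal V_{\sigma_J}$, the Hessian of $H_0\circ\tilde F$ in $I$ is bounded, and
\[ H_0\circ\tilde F(\theta,I)=f(\theta)+(\omega+g_J(\theta))\cdot I+O(|I|^2) \]
with $f$ analytic and bounded. In these coordinates $\mathcal T$ is the graph of $\nabla z$, where $z=(u-\tilde u)\circ U_J$ is periodic and $\nabla z=O(\delta^{\nu+\beta})$. Since $H_0=e+O(\delta^l)$ on $\mathcal T$, we obtain
\[ f+\omega\cdot\nabla z=e+O(\delta^{2\nu+2\beta})\quad\mbox{on }\T^n. \]
Let $\tilde z=\Sm_{\sigma_{J+1}}z$. By (S1) and (S3), the same estimate holds for $\tilde z$ on the strip $\sigma_{J+1}=2r$, and $\nabla\tilde z=O(\delta^{\nu+\beta})$ there. We set
\[ F_0(\theta,I)=\tilde F(\theta,I+\nabla\tilde z(\theta)). \]
The three estimates on $G$ follow. By Cauchy's inequality, the derivative of $DU_J^{-\top}(I+\nabla\tilde z)$ is bounded on $\mathcal V_r$, so $DF_0$ is bounded. For the same reason $DU_J^{-\top}\nabla\tilde z$ tends to zero in $C^1(\T^n)$. The last assertions follow, since $U_J\to U$ and $\nabla\tilde u\to\Gamma$ in $C^1(\T^n)$.
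\end{proof}

\subsection{Iteration and convergence}

We use the analytic KAM theorem in the form given by Salamon. The next statement is~\cite[Theorem~1]{Sal04}, with a loss of one half of the domain and with the auxiliary matrix taken to be the Hessian itself.

\begin{proposition}\label{sal}
Let $\gamma'>0$, $\tau'>n-1$, $\nu=\tau'+1$ and $M\geq1$. There exist $\mu_*>0$ and $C$ such that the following holds for $0<r\leq1$, $0<\mu\leq\mu_*$ and $\omega'\in D_{\gamma',\tau'}$. Let $G$ be real-analytic on $\mathcal V_r$, with
\[ \Big|G(\theta,0)-\int_{\T^n}G(\,.\,,0)\Big|\leq\mu r^{2\nu},\qquad|\nabla_IG(\theta,0)-\omega'|\leq\mu r^\nu, \]
\[ |\nabla_I^2G|\leq M,\qquad\Big|\Big(\int_{\T^n}\nabla_I^2G(\,.\,,0)\Big)^{-1}\Big|\leq M. \]
Then there is a real-analytic symplectic map $\psi:\mathcal V_{r/2}\to\mathcal V_r$ such that $G^+=G\circ\psi$ satisfies $\nabla_\theta G^+(\theta,0)=0$ and $\nabla_IG^+(\theta,0)=\omega'$, and on $\mathcal V_{r/2}$
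\[ |\psi-\Id|\leq C\mu r,\qquad|D\psi-\Id|\leq C\mu,\qquad|\nabla_I^2G^+-\nabla_I^2G|\leq C\mu. \]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm2}, part $(1)$]
We run the scheme of~\cite{Mos70} and~\cite{Sal04}, starting from the map $F_0$ of Proposition~\ref{approx} with $r$ small. Let $\epsilon=r^l$ and $0<\rho\leq r^{\nu+\beta/2}$. Put
\[ r_j=4^{-j}r,\qquad H_0'=\Sm_\delta H',\qquad H_j'=\Sm_{r_j}H'\quad(j\geq1). \]
Since $\delta^l\leq r^{2\nu+\beta}$, (S2) shows that $H'_{j+1}-H'_j=O(r_j^{2\nu+\beta})$ on the strip $Ar_j$, for all $j\geq0$ and any fixed $A$. By Proposition~\ref{approx} and (N2), the function $H_0'\circ F_0$ satisfies the hypotheses of Proposition~\ref{sal} on $\mathcal V_{r_0}$, with $\mu_0=O(r^{\beta/2})$ and with a constant $M$ independent of $r$.

Suppose that $|DF_j|\leq2C_0$, and that $H_j'\circ F_j$ satisfies these hypotheses on $\mathcal V_{r_j}$ with $\mu_j=O(r_j^{\beta/2})$ and with the constant $2M$. Let $\psi_j$ be the resulting map, and set $F_{j+1}=F_j\circ\psi_j$ on $\mathcal V_{2r_{j+1}}$. For $r$ small,
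\[ |DF_{j+1}|\leq C_0\prod_{i\leq j}(1+C\mu_i)\leq2C_0. \]
Since $F_{j+1}$ is real-analytic, its imaginary part is $O(r_j)$. Hence $(H'_{j+1}-H'_j)\circ F_{j+1}$ is $O(r_j^{2\nu+\beta})$ on $\mathcal V_{2r_{j+1}}$, with a constant independent of $j$. By Cauchy's inequality, $H'_{j+1}\circ F_{j+1}$ satisfies the first two hypotheses on $\mathcal V_{r_{j+1}}$, with $\mu_{j+1}=O(r_{j+1}^{\beta/2})$. The Hessian in $I$ has changed by $O(r^{\beta/2})$ in total, so the last two hold with $2M$. This closes the induction.

The embeddings $\Psi_j=F_j(\,.\,,0)$ satisfy $\Psi_{j+1}-\Psi_j=O(r_j^{1+\beta/2})$ on the strip $r_j/2$. By Cauchy's inequality they converge in $C^{1+\beta/4}(\T^n)$ to a map $\Psi'$. Denoting Hamiltonian vector fields by $X$, we have $X_{H_j'}\circ\Psi_{j+1}=D\Psi_{j+1}\,\omega'$. So for $r$ small the limit satisfies
\begin{equation}\label{family}
X_{H'}\circ\Psi'=D\Psi'\,\omega',\qquad|\Psi'-\Psi_0|_{1+\beta/4}\leq r^{\beta/8}.
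\end{equation}
If $r$ is small, every solution of~\eqref{family} is as close to $\Psi$ as we wish in the $C^1$ topology. It is then of the form $(U',\Gamma'\circ U')$ with $U'$ a diffeomorphism, its image lies in $\mathcal U$ and in the region where the bump function equals one, and it satisfies (N2).
\end{proof}

\subsection{Measure estimate}

\begin{proof}[Proof of Theorem~\ref{thm2}, part $(2)$]
Let $\Omega=\{\omega'\in D_{\gamma/2,\tau'}\;|\;|\omega'-\omega|\leq\rho\}$. We first check that $\Omega$ has positive measure if $\rho$ is small. Suppose that the slab $\{|k\cdot\omega'|<\frac\gamma2|k|^{-\tau'}\}$ meets the ball $\{|\omega'-\omega|\leq\rho\}$. Since $\omega\in D_{\gamma,\tau}$, we must have
\[ |k|^{\tau+1}\geq\gamma/(2\rho),\qquad|k\cdot\omega|\leq2\rho|k|. \]
The numbers $k\cdot\omega$ with $|k|<2N$ are $\gamma(4N)^{-\tau}$-separated. So there are $O(\rho N^{\tau+1})$ such vectors with $N\leq|k|<2N$, and each of them removes a proportion $O(\rho^{-1}N^{-\tau'-1})$ of the ball. The sum over dyadic $N$ is a tail of the convergent series $\sum N^{\tau-\tau'}$, and it tends to zero with $\rho$.

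Let $\mathcal F$ be the set of pairs $(\Psi',\omega')$ which satisfy~\eqref{family} with $\omega'\in\Omega$. It is compact for the $C^1$ topology, so the union $\mathcal K$ of the corresponding tori is compact.

If $r$ is small, all these tori satisfy (T1), (T2) and (T3) with the same $L$, $T_0$ and $\kappa$. For (T2) and (T3), this holds because the $U'$ and their inverses are bounded in $C^{1+\beta/4}$. For (T1), fix a time over which the averages of $\Theta$ along the linear flow are uniformly close to $\int\Theta$. This property persists for nearby $\Theta'$ and $\omega'$. It extends to all sufficiently long times by subdivision, and we conclude with~\eqref{NT}.

Choose $\tau'<\alpha<l/2-1$. Proposition~\ref{iterative} then applies to all these tori with the same sequences $T_j$ and $\delta_j$. We claim that for any two elements of $\mathcal F$ and any $x$,
\begin{equation}\label{lip}
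|\omega''-\omega'|\leq C\,|\Gamma''(x)-\Gamma'(x)|.
\end{equation}

There is $j_0$, independent of $\omega'\in\Omega$, such that for $j\geq j_0$ one can find $T\in[T_j,2T_j]$ and $k\in\Z^n$ with $|T\omega'-k|\leq\delta_j$. To see this, apply Proposition~\ref{birk} at $\theta=T_j\omega'$ to a bump function supported in $B_{\delta_j}(0)$. Its integral is of order $\delta_j^n$, and the error is $O(\delta_j^{-s}T_j^{1-s/\tau'})$. As $T_j$ is a constant multiple of $\delta_j^{-\alpha}$ and $\alpha>\tau'$, the error is $o(\delta_j^n)$ if $s$ is large.

Let $d=|\Gamma''(x)-\Gamma'(x)|$, and suppose that $d<\delta_j/(4LT_j)$ for some $j\geq j_0$. Take $T$ and $k$ as above. Let $W$ be the generating function at $x$ associated with the torus of frequency $\omega'$, and let $x'=U'(V'(x)+T\omega')$. By~\eqref{G2}, \eqref{ontorus} and $\eta L\leq1/2$, the map
\[ y'\longmapsto b_T(x)\big(-\partial_1W(x,y')-\Gamma'(x)\big) \]
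vanishes at $x'$ and has a derivative within $1/2$ of the identity. Its image contains $B_{\delta_j/2}(0)$. So $\Gamma''(x)=-\partial_1W(x,y')$ for some $y'\in B_{\delta_j}(x')$. By~\eqref{G1}, the orbit of $(x,\Gamma''(x))$ lies above $y'$ at time $T$. As $x'=x+k+O(\delta_j)$, we get
\[ T\omega''=V''(y')-V''(x)=k+O(\delta_j)=T\omega'+O(\delta_j). \]
Thus $|\omega''-\omega'|\leq C\delta_j/T_j$. The sequence $\delta_j/T_j$ is geometric, so~\eqref{lip} follows by taking the largest admissible $j$, or by letting $j$ tend to infinity if $d=0$. If no $j\geq j_0$ is admissible, then $d$ is bounded from below and~\eqref{lip} is obvious.

By~\eqref{lip} and part $(1)$, each fiber $\mathcal K\cap(\{x\}\times\R^n)$ is mapped onto $\Omega$ by a $C$-Lipschitz map. Its measure is therefore at least $C^{-n}\mathrm{Leb}(\Omega)$, and Fubini's theorem gives $\mathrm{Leb}(\mathcal K)\geq C^{-n}\mathrm{Leb}(\Omega)>0$.
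\end{proof}

\begin{thebibliography}{CNP13}

\bibitem[AK06]{AK06} A.~Avila and R.~Krikorian, \emph{Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles}, Ann. of Math. \textbf{164} (2006), 911--940.

\bibitem[Alb07]{Alb07} J.~Albrecht, \emph{On the existence of invariant tori in nearly-integrable Hamiltonian systems with finitely differentiable perturbations}, Regul. Chaotic Dyn. \textbf{12} (2007), 281--320.

\bibitem[Arn63]{Arn63} V.~I.~Arnold, \emph{Proof of a theorem of A.~N.~Kolmogorov on the invariance of quasi-periodic motions under small perturbations of the Hamiltonian}, Russian Math. Surveys \textbf{18} (1963), no.~5, 9--36.

\bibitem[Arn08]{Arn08} M.-C.~Arnaud, \emph{Fibr\'es de Green et r\'egularit\'e des graphes $C^0$-lagrangiens invariants par un flot de Tonelli}, Ann. Henri Poincar\'e \textbf{9} (2008), 881--926.

\bibitem[AX16]{AX16} M.-C.~Arnaud and J.~Xue, \emph{A $C^1$ Arnol'd-Liouville theorem}, arXiv:1612.08755.

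\bibitem[Bou18]{Bou18} A.~Bounemoura, \emph{Positive measure of KAM tori for finitely differentiable Hamiltonians}, arXiv:1812.03067.

\bibitem[Cam64]{Cam64} S.~Campanato, \emph{Propriet\`a di una famiglia di spazi funzionali}, Ann. Scuola Norm. Sup. Pisa \textbf{18} (1964), 137--160.

\bibitem[CL10]{CL10} R.~Calleja and R.~de la Llave, \emph{A numerically accessible criterion for the breakdown of quasi-periodic solutions and its rigorous justification}, Nonlinearity \textbf{23} (2010), 2029--2058.

\bibitem[CNP13]{CNP13} D.~Coronel, A.~Navas and M.~Ponce, \emph{On bounded cocycles of isometries over minimal dynamics}, J. Mod. Dyn. \textbf{7} (2013), 45--74.

\bibitem[CW13]{CW13} C.-Q.~Cheng and L.~Wang, \emph{Destruction of Lagrangian torus for positive definite Hamiltonian systems}, Geom. Funct. Anal. \textbf{23} (2013), 848--866.

\bibitem[DY18]{DY18} S.~Das and J.~A.~Yorke, \emph{Super convergence of ergodic averages for quasiperiodic orbits}, Nonlinearity \textbf{31} (2018), 491--501.

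\bibitem[FK18]{FK18} B.~Fayad and R.~Krikorian, \emph{Some questions around quasi-periodic dynamics}, arXiv:1809.10375.

\bibitem[GL08]{GL08} A.~Gonz\'alez-Enr\'iquez and R.~de la Llave, \emph{Analytic smoothing of geometric maps with applications to KAM theory}, J. Differential Equations \textbf{245} (2008), 1243--1298.

\bibitem[Her79]{Her79} M.~R.~Herman, \emph{Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES \textbf{49} (1979), 5--233.

\bibitem[KO89]{KO89} Y.~Katznelson and D.~Ornstein, \emph{The differentiability of the conjugation of certain diffeomorphisms of the circle}, Ergodic Theory Dynam. Systems \textbf{9} (1989), 643--680.

\bibitem[Kol54]{Kol54} A.~N.~Kolmogorov, \emph{On conservation of conditionally periodic motions for a small change in Hamilton's function}, Dokl. Akad. Nauk SSSR \textbf{98} (1954), 527--530.

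\bibitem[Kou19]{Kou19} C.~E.~Koudjinan, \emph{A KAM theorem for finitely differentiable Hamiltonian systems}, arXiv:1909.04099.

\bibitem[Mac83]{Mac83} R.~S.~MacKay, \emph{A renormalisation approach to invariant circles in area-preserving maps}, Physica D \textbf{7} (1983), 283--300.

\bibitem[Mos62]{Mos62} J.~Moser, \emph{On invariant curves of area-preserving mappings of an annulus}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1962), 1--20.

\bibitem[Mos70]{Mos70} J.~Moser, \emph{On the construction of almost periodic solutions for ordinary differential equations}, Proc. Internat. Conf. on Functional Analysis and Related Topics (Tokyo, 1969), Univ. of Tokyo Press, 1970, 60--67.

\bibitem[Pau26]{Pau26} J.~Paulusch, \emph{Invariant Lagrangian tori of class $C^n$ in nearly integrable Hamiltonian systems with $C^{2n}$ perturbations satisfying a Dini condition}, arXiv:2612.03314.

\bibitem[P\"os82]{Pos82} J.~P\"oschel, \emph{Integrability of Hamiltonian systems on Cantor sets}, Comm. Pure Appl. Math. \textbf{35} (1982), 653--696.

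\bibitem[Sal04]{Sal04} D.~A.~Salamon, \emph{The Kolmogorov-Arnold-Moser theorem}, Math. Phys. Electron. J. \textbf{10} (2004), Paper 3.

\bibitem[SZ89]{SZ89} D.~Salamon and E.~Zehnder, \emph{KAM theory in configuration space}, Comment. Math. Helv. \textbf{64} (1989), 84--132.

\bibitem[Yoc84]{Yoc84} J.-C.~Yoccoz, \emph{Conjugaison diff\'erentiable des diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition diophantienne}, Ann. Sci. \'Ecole Norm. Sup. \textbf{17} (1984), 333--359.

\end{thebibliography}

\end{document}
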